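\documentclass[reqno]{amsart}
\usepackage{enumerate,amssymb,amsmath}

\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Cent}{\mathrm{C}}
\newcommand{\Norm}{\mathrm{N}}
\newcommand{\Zen}{\mathrm{Z}}
\newcommand{\wt}{\widetilde}
\renewcommand{\figurename}{Algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Testing primitivity of matrix groups in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an irreducible subgroup of $\GL_n(\F_q)$, given by generators. We
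show that a system of imprimitivity for $G$, if there is one, can be found in
randomized time polynomial in the length of the input, without number-theoretic
oracles. We also give a constructive form of Aschbacher's theorem: a
polynomial-time algorithm, deterministic apart from factoring polynomials,
either exhibits a geometric structure preserved by $G$ or proves that $G$ is
almost simple modulo scalars. Both algorithms work in the Lie algebra of
derivations of the matrix algebra, whose homogeneous components take the place
of multidimensional root spaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main results}
Most computations with a matrix group $G$ over a finite field begin with a
search for a structure on the natural module $V$ that $G$ preserves, because
such a structure replaces $G$ by smaller groups. An invariant subspace can be
found in polynomial time \cite{Ronyai}. If there is none, the next structure to
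look for is a \emph{block system}, that is, a decomposition
$V=W_1\oplus\cdots\oplus W_d$ into $d\ge2$ nonzero subspaces that are permuted
by $G$. An irreducible group is \emph{imprimitive} if it has a block system, and
\emph{primitive} otherwise.

Primitivity of a permutation group is easily tested in polynomial time. For
matrix groups a practical test has been available since 1996 \cite{HLOR1} but,
to our knowledge, no polynomial-time test has been known, even a randomized one.
Our first theorem supplies such a test. Throughout, $\F=\F_q$ has characteristic
$p$, the space $V$ is $\F^n$ with $n\ge2$, and $G\le\GL(V)$ is given by a
generating set $X$.

\begin{theorem}\label{th:main}
There is a randomized algorithm that, given an irreducible group $G$ and
$0<\epsilon<1$, returns either a block system for $G$ or the answer
``primitive''. If $G$ is imprimitive, the latter answer has probability at most
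$\epsilon$. The running time is polynomial in $n$, $|X|$, $\log q$, and
$\log(1/\epsilon)$.
\end{theorem}

Block systems form one of the classes in Aschbacher's theorem \cite{Asch}, on
which the geometric approach to matrix group recognition is built (see the
survey \cite{OBrien}). That approach needs an algorithm that places a given
group in \emph{some} class. For this task we can do without random group
elements.

Following \cite{Ronyai}, we call an algorithm an \emph{f-algorithm} if it is
deterministic but may call an oracle for factoring univariate polynomials over
finite fields. We write $E=\End_\F(V)$, identify $\F$ with the scalar matrices,
and put $Z=\F^\times$.

\begin{theorem}\label{th:asch}
There is an f-algorithm, polynomial in $n$, $|X|$, and $\log q$, that returns
one of the following for any $G\le\GL(V)$.
\begin{enumerate}[(a)]
\item A proper nonzero $G$-invariant subspace.
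\item A block system.
\item A field $\K$ with $\F\subsetneq\K\subseteq E$, normalized by $G$.
\item A decomposition $V=U\otimes W$ with $\dim U,\dim W>1$, preserved by $G$.
\item A basis $\mathcal U$ of $E$ such that $\mathcal UZ$ is a group normalized
by $G$ and $\mathcal UZ/Z$ is elementary abelian.
\item A decomposition $V=V_1\otimes\cdots\otimes V_k$ with $k\ge2$, whose
factors are permuted transitively by $G$.
\item The (correct) statement that $GZ/Z$ is almost simple and that the preimage
of its socle is absolutely irreducible.
\end{enumerate}
\end{theorem}

Outcomes (a)--(f) correspond to Aschbacher's classes $\mathcal C_1$--$\mathcal
C_4$, $\mathcal C_6$, and $\mathcal C_7$. We do not subdivide (g) further by
subfields and invariant forms. As in Aschbacher's theorem, the outcomes are not
mutually exclusive, so Theorem \ref{th:asch} does not imply Theorem
\ref{th:main}.

By Berlekamp's algorithms \cite{Berl}, a polynomial f-algorithm is a Las Vegas
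polynomial-time algorithm, and it runs in \emph{deterministic} polynomial time
when $p$ is bounded. (The preprint \cite{OpenAI} announces deterministic
factoring for all $p$; we do not rely on it.) Neither theorem needs discrete
logarithms or integer factorization. We have made no attempt to keep the
exponents small.

\subsection{Invariant subalgebras}
The group $G$ acts on $E$ by conjugation. All subalgebras of $E$ are associative
and contain $\F$. The following standard lemma turns subalgebras into geometric
structures.

\begin{lemma}\label{lem:sub}
\begin{enumerate}[(i)]
\item If $G$ is irreducible, every $G$-invariant subalgebra $B$ of $E$ is
semisimple. If its centre $\Zen(B)$ is not a field, $B$ determines a block
system. If $\Zen(B)$ is a field and $\F\ne B\ne E$, then $B$ determines an
outcome (c) or (d).
\item If $B_1,\ldots,B_k$ are pairwise commuting subalgebras that generate $E$,
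then each is a full matrix algebra over $\F$, and
$E=B_1\otimes\cdots\otimes B_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The radical $I$ of $B$ is nilpotent and $G$-invariant, so $IV$ is a proper
submodule and $I=0$. The primitive idempotents of $\Zen(B)$ are permuted by $G$.
If there are at least two, their images form a block system. If $\Zen(B)$ is a
field larger than $\F$, we have (c). If $\Zen(B)=\F$, then $V=U\otimes W$ with
$B=\End(U)\otimes1$. By the Skolem--Noether theorem each element of $G$ then has
the form $g_U\otimes g_W$.

(ii). The radical of $B_i$ generates a nilpotent ideal of $E$, and the centre of
$B_i$ is central in $E$. So each $B_i$ is central simple over the finite field
$\F$. Their tensor product is simple and maps onto $E$.
\end{proof}

\subsection{Primitive permutation groups}
We need the following part of the O'Nan--Scott theorem; see \cite{LPS} and
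\cite[Chapter 4]{DM}, in particular Theorem 4.7B there for case (III).

\begin{theorem}\label{th:ons}
Let $P$ be a primitive permutation group of degree $d\ge2$, with point
stabilizer $H$ and socle $A$. If $A$ is abelian, then it is regular,
self-centralizing, and the unique minimal normal subgroup. Otherwise
$A=T_1\times\cdots\times T_k$, where the $T_i$ are copies of a nonabelian simple
group $T$, the centralizer $\Cent_P(A)$ is trivial, and $R=H\cap A$ satisfies
one of the following.
\begin{enumerate}[(I)]
\item There is a partition of $\{1,\ldots,k\}$ into parts $I$ of size at least
$2$, permuted transitively by $P$, such that $R$ is the direct product of one
diagonal subgroup isomorphic to $T$ from each $\prod_{i\in I}T_i$. Here
$|A|\le d^2$.
\item $R=R_1\times\cdots\times R_k$ with $1<R_i<T_i$, and $P$ is transitive on
the $T_i$. Here $d=|T_1:R_1|^k$.
\item $R=1$, and $H$ permutes the $T_i$ faithfully and transitively. Here
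$d=|T|^k$.
\end{enumerate}
\end{theorem}

Let $\mu$ be the least degree of a faithful permutation representation of $T$.
As $\mu\ge5$, in all three cases
\begin{equation}\label{eq:mu}
\mu^k\le d^2\quad\mbox{and}\quad 2^k\le d.
\end{equation}
We also use three consequences of the classification of finite simple groups.
\begin{enumerate}[(G1)]
\item If $A$ is a faithful irreducible module over a prime field for a finite
group $Q$, then $|H^1(Q,A)|<|A|$ \cite[Theorem A]{AG}.
\item There is an absolute constant $c_0$ such that every maximal subgroup of an
almost simple group is generated by $c_0$ independent uniformly random elements
of it with probability at least $1/e$ \cite[Theorem 3]{BLS}.
\item For every prime $\ell$, a proportion of at least $1/(2m)$ of the elements
of $\Alt_m$, or of a simple classical group of dimension $m$, have order prime
to $\ell$ \cite{BPS}.
\end{enumerate}

\subsection{Some difficulties}
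Practical algorithms exist for block systems \cite{HLOR1}, tensor products
\cite{LO1}, tensor-induced groups \cite{LO2}, and normalizers of extraspecial
groups \cite{BNS}, but they have no polynomial bound that covers all inputs.
Polynomial-time reductions are known for semilinear and subfield groups
\cite{CNR}, and there is a primitivity test for nilpotent groups \cite{DF}. The
polynomial-time algorithms of \cite{BB,BBS,HLO} are randomized and concern the
normal structure of $G$. Given a suitable normal subgroup, Clifford theory
produces a geometric structure \cite{HLOR2}. But a block system need not come
from a normal subgroup: in characteristic $7$, the $5$-dimensional irreducible
representation of $\Alt_5$ is monomial.

The closest earlier idea is that of Parker and Ryba, who look for invariant
subalgebras among the submodules of $E\cong V\otimes V^*$; see \cite{Ryba}. A
polynomial bound meets two obstacles here. Firstly, a simple module may occur in
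the socle of $E$ with large multiplicity, and then there are exponentially many
copies of it to try. Secondly, in small characteristic the socle of $E$ may miss
the structure. For instance, if $G$ induces $\Sym_d$ on $d\ge3$ blocks and $p$
divides $d$, then $\F$ is the only simple submodule of the algebra spanned by
the projections onto the blocks.

Cohen and Roozemond \cite{CR} met analogous obstacles when computing Chevalley
bases in characteristics $2$ and $3$, where root spaces need not be
one-dimensional. They treat each root space as a whole and locate the required
subspaces by means of centralizers. When the algebra shows too little, they pass
to its Lie algebra of derivations. Our approach resembles theirs, with $G$ in the role
of the Cartan subalgebra. We work in
\[
L=\Der(E)=E/\F=\mathfrak{pgl}(V),
\]
and the homogeneous components of the socle of $L$ play the part of root spaces.
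We let a whole component generate a subalgebra of $E$ and take its centre. This
finds a block system whenever some normal subgroup would, although that subgroup
is never constructed. When all normal subgroups are homogeneous, the isomorphism
type of a component still determines the kernel of the action on the blocks, and
we rebuild the action from there.

\subsection{Computing with modules and groups}
We use the following tools without further comment.

There are polynomial f-algorithms for composition series of modules and for the
explicit Wedderburn decomposition of a semisimple algebra \cite{Ronyai}. So the
structures in Lemma \ref{lem:sub} can be computed. Homomorphism spaces are found
by linear algebra. Hence we can list a simple submodule $S$ of each isomorphism
type occurring in a given module, and compute the sum of all submodules
isomorphic to $S$.

In a permutation group we can, in deterministic polynomial time, test membership
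and compute a presentation, point stabilizers, the socle and its simple factors,
and centralizers of normal subgroups; we can also sample uniformly
\cite{Seress,KaLu}. Suppose an action of $G$ is given by the images of $X$.
Schreier's lemma gives generators for a point stabilizer in $G$. By carrying
matrices along in Sims's algorithm, we can lift permutations to $G$ and find
elements whose normal closure is the kernel.

In a matrix group there are Monte Carlo polynomial-time algorithms for nearly
uniform random elements \cite{Babai91} and for normal closures \cite{BCFLS}.

\begin{figure}[ht]
\begin{tabbing}
\quad\quad\=\quad\=\quad\=\kill
{\sc FindBlocks}\\
{\bf in:}\>\> An irreducible group $G=\langle X\rangle\le\GL(V)$.\\
{\bf out:}\>\> A block system for $G$, or \emph{fail}.\\
{\bf begin}\\
{\footnotesize1}\> {\bf let} $\mathcal S$ consist of one simple submodule of $L$ of each type,\\
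{\footnotesize2}\> {\bf if} $\Zen(B_S)$ is not a field for some $S\in\mathcal S$ {\bf then return} its block system,\\
{\footnotesize3}\> {\bf let} $S$ be a random member of $\mathcal S$,\\
{\footnotesize4}\> {\bf let} $P=$ {\sc FindPermutations}($G$, $S$),\\
{\footnotesize5}\> {\bf let} $\Omega=$ {\sc IdentifyAction}($P$, $n$),\\
{\footnotesize6}\> {\bf return} {\sc Induce}($G$, $\Omega$).\\
{\bf end}
\end{tabbing}
\caption{Finding a block system}\label{alg}
\end{figure}

\subsection{Algorithm \ref{alg}}
Theorem \ref{th:main} is proved by repeating Algorithm \ref{alg}. The algebras
$B_S$ of line 2 are studied in Section \ref{sec:comp}, and in Section
\ref{sec:frames} they lead to a proof of Theorem \ref{th:asch}.

Lines 3--5 make random guesses. {\sc FindPermutations} (Section \ref{sec:perm})
represents the group induced by $G$ on $S$ as a permutation group. {\sc
IdentifyAction} (Section \ref{sec:ident}) finds in this group the action on the
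blocks, and {\sc Induce} (Section \ref{sec:concl}) finds the blocks themselves.
Each step is allowed the polynomial time that it needs when all earlier guesses
were right. If it takes longer, or meets input not of the expected form, the
algorithm returns \emph{fail}. All constants implied by $O(1)$ are absolute.

\section{Homogeneous components}\label{sec:comp}

For a subspace $M$ of $L$, we write $\wt M$ for its preimage in $E$. For a
simple submodule $S$ of $L$, let $L_S$ be the sum of all submodules of $L$
isomorphic to $S$, and let $B_S$ be the subalgebra of $E$ generated by
$\wt{L_S}$. It is $G$-invariant and differs from $\F$. There are fewer than
$n^2$ isomorphism types $S$, so all $B_S$ can be computed by a polynomial
f-algorithm.

A semisimple module is \emph{homogeneous} if all its simple submodules are
isomorphic. If $G$ is irreducible, then $V$ is semisimple for every normal
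subgroup of $G$, by Clifford's theorem.

\begin{lemma}\label{lem:lift}
Let $N$ be a finite group with no quotient of order $p$. Let $U$ be an $\F
N$-module and $U_0$ a submodule on which $N$ acts trivially. Then every vector
of $U$ that is fixed by $N$ modulo $U_0$ is fixed by $N$.
\end{lemma}

\begin{proof}
For such a vector $x$, the map $g\mapsto x^g-x$ is a homomorphism from $N$ to
the elementary abelian $p$-group $U_0$.
\end{proof}

\begin{proposition}\label{prop:comp}
Let $G$ be irreducible.
\begin{enumerate}[(i)]
\item If some normal subgroup of $G$ is not homogeneous on $V$, then $\Zen(B_S)$
is not a field for some $S$.
\item If some non-scalar normal subgroup of $GZ$ is not absolutely irreducible,
then $B_S\ne E$ for some $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
We start with an observation. Let $N$ be a normal subgroup of $GZ$ with no
quotient of order $p$, put $C=\Cent_E(N)$, and let $S$ be a simple submodule of
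$C/\F$. Then $N$ acts trivially on $S$, hence on $L_S$. By Lemma \ref{lem:lift}
it centralizes $\wt{L_S}$, so
\begin{equation}\label{eq:cent}
\wt S\subseteq B_S\subseteq C.
\end{equation}

(i). Choose $N$ minimal among the normal subgroups of $G$ that are not
homogeneous, and put $N_0=O^p(N)$. Suppose that $N_0$ is homogeneous, and let
$W_1,W_2$ be simple $N$-submodules of $V$. Then $\Hom_{N_0}(W_1,W_2)\neq0$. The
$p$-group $N/N_0$ fixes a nonzero vector of this space, so $W_1\cong W_2$. This
makes $N$ homogeneous, a contradiction. Therefore $N_0$ is not homogeneous, and
$N=N_0$ has no quotient of order $p$.

Let $D$ be the span of the projections onto the homogeneous components of $N$ on
$V$. It is $G$-invariant, lies in $\Zen(C)$, and differs from $\F$. Take a
simple submodule $S$ of $D/\F$. By \eqref{eq:cent}, $\wt S\subseteq\Zen(B_S)$. A
non-scalar $x\in\wt S$ has an eigenvalue $\lambda\in\F$, and $x-\lambda$ is a
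nonzero singular element of $\Zen(B_S)$.

(ii). Let $N_1$ be the given subgroup. As $V$ is semisimple for $N_1$, we have
$\Cent_E(N_1)\ne\F$. Let $N/Z$ be a minimal normal subgroup of $GZ/Z$ contained
in $N_1Z/Z$. Then $\F\ne C\ne E$. Suppose that $N$ has a quotient of order $p$.
Since $p\nmid|Z|$, so does $N/Z$, which is therefore a $p$-group. Then
$N=Z\times O_p(N)$, whereas an irreducible group has no nontrivial normal
$p$-subgroup. So \eqref{eq:cent} applies to any simple submodule $S$ of $C/\F$.
\end{proof}

Iterating part (i) gives the procedure {\sc Refine}, which we shall apply to
simple submodules of $L$.

\begin{proposition}\label{prop:refine}
There is a polynomial f-algorithm {\sc Refine} that, given a simple $\F
G$-module $M$, returns a decomposition $M=\bigoplus_{j\in J}M_j$ into nonzero
subspaces permuted transitively by $G$, possibly with $|J|=1$, which has the
following property. Every normal subgroup of $G$ that acts trivially on $J$ is
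homogeneous on each $M_j$.
\end{proposition}

\begin{proof}
Start with $|J|=1$. Given a decomposition, the stabilizer $G_j$ of $M_j$ is
irreducible on $M_j$, and Schreier's lemma gives at most $|J||X|$ generators for
it. Compute the algebras $B_S$ for the action of $G_j$ on $M_j$. If one of them
has a centre that is not a field, it gives a block system for $G_j$ on $M_j$.
The translates of this system refine the decomposition of $M$, and we repeat.

As $|J|$ at least doubles each time, there are at most $\log_2\dim M$
refinements. At the end, every normal subgroup of $G_j$ is homogeneous on $M_j$,
by Proposition \ref{prop:comp}(i). The other summands are conjugate to $M_j$.
\end{proof}

\section{Finding frames and tensor factors}\label{sec:frames}

In this section we prove Theorem \ref{th:asch}. Replacing $G$ by $GZ$ changes
neither the invariant subspaces nor the action on $E$, so in the proofs we
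assume $Z\le G$.

If $G$ is reducible we return (a). If it is irreducible and
$\Cent_E(G)\ne\F$, this centralizer is a field and we return (c). Otherwise we
compute a set $\mathcal S$ containing one simple submodule of $L$ of each type.
If $\wt S$ generates a proper subalgebra of $E$ for some $S\in\mathcal S$, Lemma
\ref{lem:sub}(i) yields (b), (c), or (d).

So we may assume that $\wt S$ generates $E$ for every $S\in\mathcal S$. By
Proposition \ref{prop:comp}(ii), every non-scalar normal subgroup of $G$ is then
absolutely irreducible. Let $N/Z$ be a minimal normal subgroup of $G/Z$.

\begin{lemma}\label{lem:socle}
The centralizer of $N/Z$ in $G/Z$ lies in $N/Z$. In particular, $N/Z$ is the
only minimal normal subgroup of $G/Z$.
\end{lemma}

\begin{proof}
An element $g$ that centralizes $N/Z$ defines a homomorphism
$\chi_g:N/Z\to Z$ by $x\mapsto[x,g]$. The map $g\mapsto\chi_g$ is a homomorphism
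with kernel $\Cent_G(N)=Z$. So the centralizer embeds in $\Hom(N/Z,Z)$. This
group is trivial if $N/Z$ is nonabelian, and has order at most $|N/Z|$ if $N/Z$
is abelian.
\end{proof}

\subsection{Three methods}
For each $S\in\mathcal S$ we run {\sc Refine}, obtaining
$S=\bigoplus_{j\in J}S_j$, and try the following methods.

\begin{itemize}
\item{} [Perm]: This applies if the kernel of $G$ on $J$ is scalar. Then we have
$G/Z$ as a permutation group, and we compute its socle $N/Z$ and lift generators
of the simple factors to $G$. We return (e) if the socle is abelian, (g) if it
is nonabelian simple, and (f) otherwise. Sections \ref{sec:ab} and
\ref{sec:nonab} show how these structures are obtained from $N$.

\item{} [Frame]: Suppose that $p\nmid n$ and that each $S_j$ is spanned by the
image of a single invertible matrix $u_j$ of trace zero. Enumerate the group
generated by the $u_j$ modulo $Z$, giving up if it has more than $n^2$ elements.
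The method applies if the enumeration ends with an elementary abelian group.
Its preimage spans $E$, because $\wt S$ generates $E$. It is normalized by $G$,
because $G$ permutes the lines $\F u_j$. So a transversal for $Z$ is an outcome
(e).

\item{} [C]: Join $i,j\in J$ if $\wt{S_i}$ does not centralize $\wt{S_j}$. The
method applies if this graph is disconnected. Its connected components then
generate pairwise commuting subalgebras that together generate $E$ and are
permuted transitively by $G$. Lemma \ref{lem:sub}(ii) gives (f).
\end{itemize}

If no method applies to any $S\in\mathcal S$, we return (g). To justify this, we
must show that some method applies unless $N/Z$ is nonabelian simple. If $N$
acts nontrivially on $J$, then [Perm] applies by Lemma \ref{lem:socle}. So it is
enough to consider modules $S$ for which $N$ acts trivially on $J$. For these,
each $S_j$ is homogeneous for $N$.

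\subsection{Abelian socle}\label{sec:ab}
Suppose that $N/Z$ is abelian, hence elementary abelian. Let $\mathcal U$ be a
transversal for $Z$ in $N$ containing $1$. The proof of Lemma \ref{lem:socle}
shows that the lines $\F u$, for $u\in\mathcal U$, afford pairwise distinct
linear characters of $N$. They span $E$, since $N$ is absolutely irreducible.
Thus $E=\bigoplus_{u\in\mathcal U}\F u$, and $\mathcal U$ is an outcome (e).

As $N/Z$ embeds in $\Hom(N/Z,Z)$, its order $n^2$ is prime to $p$. Each $u\ne1$
in $\mathcal U$ is conjugate to a different scalar multiple of itself, so it has
trace zero.

Now take any $S\in\mathcal S$ with $N$ trivial on $J$. A nonzero homogeneous
$N$-submodule of $L$ is the image of one line $\F u$, so each $S_j$ is such an
image. The corresponding matrices generate a subgroup of $N/Z$. Therefore
[Frame] applies.

\subsection{Nonabelian socle}\label{sec:nonab}
Suppose that $N/Z=T_1\times\cdots\times T_k$ with $k\ge2$ and $T_i$ nonabelian
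simple. Let $N_i$ be the derived group of the preimage of $T_i$. The $N_i$ are
perfect and commute pairwise, and $N=ZN_1\cdots N_k$. Let $B_i$ be the span of
$N_i$, which is also the span of the preimage of $T_i$. By Lemma
\ref{lem:sub}(ii), $E=B_1\otimes\cdots\otimes B_k$. As $G$ permutes the $B_i$
transitively, this is an outcome (f). Moreover, $B_i$ is the centralizer in $E$
of the perfect group $N_i^*=\prod_{h\ne i}N_h$.

Choose $S\in\mathcal S$ isomorphic to a submodule of $\bigoplus_iB_i/\F$, and
suppose that $N$ is trivial on $J$. Every simple $N$-submodule of $S$ embeds in
some $B_i/\F$, so it is centralized by $N_i^*$. Hence each homogeneous module
$S_j$ is centralized by some $N_i^*$, and Lemma \ref{lem:lift} gives
$\wt{S_j}\subseteq B_i$.

This index $i$ is determined by $j$, since distinct $B_i$ meet in $\F$. Every
$i$ occurs, since $G$ is transitive on the $B_i$. Vertices with different
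indices are not joined, so [C] applies.

\medskip
Each step of this section is a polynomial f-algorithm, and each $S$ has
dimension less than $n^2$. This finishes the proof of Theorem \ref{th:asch}.

\section{Finding permutations}\label{sec:perm}

We return to Algorithm \ref{alg}. Let $G$ be irreducible and imprimitive, and
suppose that line 2 has found nothing. By Proposition \ref{prop:comp}(i), every
normal subgroup of $G$ is homogeneous on $V$.

The group $G$ is transitive on any block system. By merging blocks we obtain a
block system $\Omega$ on which $G$ acts primitively, and we fix one. Put
$d=|\Omega|$, so that $2\le d\le n$, and let $K$ be the kernel of $G$ on
$\Omega$. The projections onto the blocks span a subalgebra $D$ of $E$, which as
a $G$-module is the permutation module $\F^\Omega$. None of these objects is
known to the algorithm.

\subsection{The kernel}

\begin{lemma}\label{lem:kernel}
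The group $G/K$ has no nontrivial normal $p$-subgroup. It acts faithfully on
every simple submodule of $D/\F$.
\end{lemma}

\begin{proof}
Suppose that a minimal normal subgroup $A$ of $G/K$ is a $p$-group. It is then
abelian, and so it is the only minimal normal subgroup. Since $K$ is
homogeneous, $C=\Cent_E(K)$ is a simple algebra. It contains $D$, and $G/K$ acts
on it and on its centre $\K$, a finite field.

Assume first that $A$ centralizes $\K$. By the Skolem--Noether theorem, the
action of $A$ is given by a homomorphism $A\to C^\times/\K^\times$. As
$p\nmid|\K^\times|$, the preimage in $C^\times$ of its image is
$\K^\times\times Q$ for a $p$-group $Q$, and $G$ normalizes $Q$. The fixed space
of $Q$ on $V$ is nonzero and $G$-invariant, so $Q=1$. Thus $A$ centralizes $D$,
contrary to its transitivity on $\Omega$.

Assume next that $A$ does not centralize $\K$. Then $G/K$ acts faithfully on
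$\K$. By Galois descent, $C$ is spanned over $\K$ by the fixed points of $G/K$,
that is, by $\Cent_E(G)$. The latter is a field, so $C$ is commutative. Being
simple, $C$ is a field. But $D$ has zero divisors. This proves the first
assertion.

Now let $A$ be any minimal normal subgroup of $G/K$. It is transitive on
$\Omega$, so its fixed points in $D$ are the scalars. By the first assertion it
has no quotient of order $p$. By Lemma \ref{lem:lift} it fixes no nonzero vector
of $D/\F$, and so it acts nontrivially on each simple submodule.
\end{proof}

We call $S\in\mathcal S$ \emph{suitable} if it is isomorphic to a submodule of
$D/\F$. Suitable modules exist. Fix one, and let $\Gamma$ be the image of $G$ in
$\GL(S)$. By Lemma \ref{lem:kernel}, $\Gamma\cong G/K$ is a primitive group on
$\Omega$. Let $A$ be its socle. Our aim is a faithful action of $\Gamma$ on
$n^{O(1)}$ points.

\subsection{Abelian socle}\label{sec:permab}
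Let $A$ be an elementary abelian $r$-group. Then $r\ne p$ and $d$ is a power of
$r$. So $\F^\Omega$ splits over the constants, and for the analysis we may
regard $S$ as a submodule of $\F^\Omega$. Run {\sc Refine} on $S$, obtaining
$S=\bigoplus_{j\in J}S_j$ with $|J|\le n$. If $A$ acts nontrivially on $J$, then
$\Gamma$ is faithful on $J$.

Otherwise $S_j$ is a homogeneous $A$-module without nonzero fixed vectors, so
the kernel $A_0$ of $A$ on $S_j$ has index $r$. The vectors of $S_j$ are
therefore functions on the set of the $r$ orbits of $A_0$ on $\Omega$. The
stabilizer of $S_j$ in $\Gamma$ normalizes $A_0$ and $A$, so it acts on this set
as a subgroup of $\mathrm{AGL}_1(r)$. Hence any nonzero $v\in S_j$ has at most
$|J|r^2\le n^3$ images under $\Gamma$. These images span $S$, so $\Gamma$ acts
faithfully on them.

\subsection{Nonabelian socle}\label{sec:permnonab}
Here we let $\Gamma$ act on a small conjugacy class, an idea that goes back to
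Beals and Babai \cite{BeB}. For a prime $s$, we write $m_s$ for the largest
power of $s$ dividing an integer $m$. The \emph{$s$-part} of a group element $g$
is its component in the Sylow $s$-subgroup of $\langle g\rangle$.

\begin{lemma}\label{lem:simple}
Let $T$ be a nonabelian finite simple group whose least faithful permutation
degree is $\mu$.
\begin{enumerate}[(i)]
\item Some prime divisor $s$ of $|T|$ satisfies $|\Aut T|_s\le\mu^{O(1)}$.
\item There is $t\in T$ of prime order $\ell$ such that $t$ has at most
$\mu^{O(1)}$ images under $\Aut T$, and $t$ is the $\ell$-part of at least
$\mu^{-O(1)}|T|$ elements of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the classification, together with the orders and degree bounds in
\cite[Chapter 5]{KL}. If $T$ is sporadic, exceptional, alternating of degree
less than $8$, or classical of dimension less than $20$, then
$|\Aut T|\le\mu^{O(1)}$ and both assertions are trivial.

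Let $T=\Alt_m$ with $m\ge8$, so that $\mu=m$. For (i), take a prime $s$ with
$m/2<s\le m$. For (ii), let $t$ be a $3$-cycle, let $\ell=3$, and let
$T_0\cong\Alt_{m-3}$ be the pointwise stabilizer of the support of $t$.

Let $T$ be classical, with natural module $U$ of dimension $m\ge20$ in
characteristic $\ell$. Then $|\Out T|\le|U|\le\mu^{O(1)}$. For (i), take an odd
prime divisor $s\ne\ell$ of $|T|$. The order formula for $\GL(U)$ gives
$|T|_s\le|U|\,(m!)_s\le|U|^2$. For (ii), write $U=U_1\oplus U_2$ with
$\dim U_1=4$, where the summands are nondegenerate and perpendicular if there is
a form. Let $t$ be an element of order $\ell$ of the classical subgroup acting
on $U_1$, and let $T_0$ be the quasisimple classical subgroup acting on $U_2$.
The centre of $T_0$ has order prime to $\ell$, and $|T:T_0|\le|U|^{O(1)}$.

In both cases $T_0$ centralizes $t$, so $t$ has at most
$|\Out T|\,|T:T_0|\le\mu^{O(1)}$ images under $\Aut T$. By (G3), at least
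$|T_0|/(2m)$ elements $y\in T_0$ have order prime to $\ell$. For each of these,
the $\ell$-part of $ty$ is $t$.
\end{proof}

Now let $A=T^k$, so that $\Gamma\le\Aut T\wr\Sym_k$. Take $s$, $\ell$, and $t$
as in the lemma. Both primes are at most $n$, so the algorithm guesses them with
probability at least $n^{-2}$. All element orders in $\Gamma$ divide $n!$. Hence
the $s$-part of $g\in\Gamma$ is $g^f$, where $f$ is congruent to $1$ modulo
$(n!)_s$ and to $0$ modulo $n!/(n!)_s$. This is computed by repeated squaring,
and likewise for $\ell$. We proceed in two steps.

\smallskip\noindent\emph{Step 1: finding $A$.} Fix $u\in A$ of order $s$ with
all $k$ coordinates nontrivial, and put $C=\Cent_\Gamma(u)$. The elements with
$s$-part $u$ are the products $uy$, where $y\in C$ has order prime to $s$. By
Frobenius's theorem on the solutions of $y^m=1$, there are at least $|C|/|C|_s$
of them. So the proportion of elements of $\Gamma$ whose $s$-part is conjugate
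to $u$ is at least $1/|C|_s$. By \eqref{eq:mu},
\[
|C|_s\le|\Aut T|_s^{\,k}\,(k!)_s\le\mu^{O(k)}2^k\le n^{O(1)}.
\]
The normal closure of $u$ in $\Gamma$ is $A$. We therefore compute the normal
closure of the $s$-part of a random element of $\Gamma$. With probability at
least $n^{-O(1)}$, this gives generators for $A$.

\smallskip\noindent\emph{Step 2: finding a small class.} Take the $\ell$-part of
a random element of $A$. With probability at least
$\mu^{-O(k)}\ge n^{-O(1)}$, it equals $(t,\ldots,t)$. Every $\Gamma$-conjugate
of this element has all its coordinates in the $\Aut T$-orbit of $t$. So its
conjugacy class has at most $\mu^{O(k)}\le n^{O(1)}$ members, and we can list
them. The class generates $A$, and $\Cent_\Gamma(A)=1$. Thus $\Gamma$ acts
faithfully on the class by conjugation.

\medskip
{\sc FindPermutations} chooses at random one of the three actions constructed
above: on $J$, on the orbit of a vector, or on a conjugacy class. It returns the
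permutations induced by $X$. We have proved the following.

\begin{proposition}\label{prop:perm}
{\sc FindPermutations} runs in polynomial time. If $S$ is suitable, then with
probability at least $n^{-O(1)}$ it returns an action of $G$ on $n^{O(1)}$
points whose kernel is $K$.
\end{proposition}

\section{Action identification}\label{sec:ident}

The action just found need not be the one on $\Omega$. To recover $\Omega$ we
use the known description of maximal subgroups \cite{AS,Kovacs}, which also
underlies the practical algorithm of \cite{CH}. What we need here is a
polynomial lower bound on the chance of obtaining a prescribed action.

\begin{proposition}\label{prop:ident}
There is a randomized algorithm {\sc IdentifyAction} whose input is a
permutation group $P$, given by generators, and an integer $n$. Its running time
is polynomial in $n$ and the length of the input. For every faithful primitive
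$P$-set $\Omega$ with $2\le|\Omega|\le n$, it returns a $P$-set isomorphic to
$\Omega$ with probability at least $n^{-O(1)}$.
\end{proposition}

\begin{proof}
We use the notation of Theorem \ref{th:ons}. Compute the socle $A$ and, if it is
nonabelian, its factors $T_i$. In the nonabelian case, choose one of (I)--(III)
at random. For a subgroup of index at most $n$, the action on cosets or on
conjugates can be computed by membership tests.

\smallskip\noindent\emph{Abelian socle.} Here $|A|=d$ and $H$ is a complement to
$A$. The group $P/A$ acts faithfully and irreducibly on $A$. So by (G1) the
number of complements is $|Z^1(P/A,A)|\le d^2$. Compute a presentation of $P/A$,
viewed as a permutation group on $A$, and lift its generators to
$y_1,\ldots,y_b\in P$. The complements correspond bijectively to the tuples
$(a_1,\ldots,a_b)\in A^b$ for which the elements $y_ia_i$ satisfy the relations.
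These tuples are the solutions of a system of linear equations over a prime
field. A uniformly random solution yields $H$ with probability at least
$d^{-2}$.

\smallskip\noindent\emph{Case (I).} As $H$ is maximal and core-free and
$1\ne R\trianglelefteq H$, we have $H=\Norm_P(R)$. So $\Omega$ is isomorphic to
the set of conjugates of $R$. A random subset of $\{1,\ldots,k\}$ is a part of
the partition with probability at least $2^{-k}$, and its images under $P$ are
then all the parts. For each part $I$, choose two random elements of
$\prod_{i\in I}T_i$. Since $T$ is $2$-generated, the chosen elements generate
$R$ with probability at least $|A|^{-2}$. By \eqref{eq:mu} the total probability
is at least $d^{-5}$.

\smallskip\noindent\emph{Cases (II) and (III).} Put $P_1=\Norm_P(T_1)$ and
$A_i=\prod_{h\ne i}T_h$, and in case (III) put $R_i=1$. Let $\Delta_i$ be the
set of $A_i$-orbits on $\Omega$. Because $R=R_1\times\cdots\times R_k$, the
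natural map
\[
\Omega\to\Delta_1\times\cdots\times\Delta_k
\]
is a bijection, and it commutes with the action of $P$. The group $P$ is
transitive on the disjoint union of the $\Delta_i$, and a point of $\Delta_1$
has stabilizer $Y=(H\cap P_1)A_1$. We have
\[
YA=P_1,\qquad Y\cap A=R_1A_1,\qquad |P_1:Y|=d^{1/k}.
\]
Thus $\Omega$ is isomorphic to the $P$-set of all sections of the map of coset
spaces $P/Y\to P/P_1$. We can compute $P_1$ as a point stabilizer in the action
on the $T_i$, so it remains to guess $Y$.

In case (III), $P_1/A$ embeds in $\Sym_k$, where subgroup chains have length at
most $2k$ \cite{Babai86}. So from any generating set of $P_1$ we can greedily
select $x_1,\ldots,x_b$, with $b\le2k$, that generate $P_1$ modulo $A$. Since
$P_1=YT_1$, there are $t_i\in T_1$ with $x_it_i\in Y$. Since $Y\cap A=A_1$, we
then have $Y=\langle A_1,x_1t_1,\ldots,x_bt_b\rangle$. Random choices of the
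$t_i$ are right with probability at least $|T|^{-2k}=d^{-2}$.

In case (II), we first show that $Y$ is maximal in $P_1$. If $Y<Y'<P_1$, then
$\Omega$ maps onto the $P$-set of sections of $P/Y'\to P/P_1$. This set has
$|P_1:Y'|^k$ elements, a number strictly between $1$ and $d$, which contradicts
primitivity. Next, $R_1=Y\cap T_1$ is normal in $Y$ but not in $P_1$, so
$Y=\Norm_{P_1}(R_1)$. In particular $Y$ contains $C=\Cent_{P_1}(T_1)$, which we
can compute because $T_1\trianglelefteq P_1$. Hence $Y/C$ is a maximal subgroup
of the almost simple group $P_1/C$.

Choose $c_0$ random elements of $P_1$. They all lie in $Y$ with probability
$d^{-c_0/k}$. Given this, they are independent and uniform in $Y$, so by (G2)
they generate $Y$ together with $C$ with probability at least $1/e$.
\end{proof}

\section{Conclusion}\label{sec:concl}

It remains to describe {\sc Induce}. Its input is a transitive action of $G$ on
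$d\ge2$ points. It computes generators for a point stabilizer $H$, and one
simple $H$-submodule of $V$ of each isomorphism type. Suppose that one of these,
say $W$, has dimension $n/d$. The translates of $W$ under $d$ coset
representatives span $V$, since $G$ is irreducible. By dimension their sum is
direct, so they form a block system, which is returned. If there is no such $W$,
the procedure fails.

If the given action is isomorphic to the action on a block system, {\sc Induce}
succeeds. Indeed, the block fixed by $H$ has dimension $n/d$. It is a simple
$H$-module, for the translates of a proper submodule would span a proper
$G$-submodule of $V$.

Now let $G$ be imprimitive. Either line 2 of Algorithm \ref{alg} succeeds, or we
are in the situation of Section \ref{sec:perm}. In the latter case, line 3 picks
a suitable module with probability at least $n^{-2}$. By Propositions
\ref{prop:perm} and \ref{prop:ident}, lines 4 and 5 then produce the action on
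$\Omega$ with probability at least $n^{-O(1)}$, and line 6 returns a block
system.

We run the algorithm $\lceil n^{O(1)}\log(1/\epsilon)\rceil$ times, factoring
polynomials by Berlekamp's Las Vegas method, and answer ``primitive'' if every
run fails. A block system that is returned can be checked directly on $X$. This
finishes the proof of Theorem \ref{th:main}.

\bigskip
In terms of complexity classes, imprimitivity of irreducible matrix groups over
finite fields lies in $\mathrm{RP}$. Applying the theorem repeatedly to block
stabilizers, as in the proof of Proposition \ref{prop:refine}, also writes any
irreducible module as one induced from a primitive module, in Monte Carlo
polynomial time.

Two questions are left open. Firstly, the answer ``primitive'' comes without a
certificate. Random group elements enter only in Sections \ref{sec:permnonab}
and \ref{sec:ident}, and we do not know how to avoid them there. Secondly,
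Theorem \ref{th:asch} finds some structure but does not decide whether a tensor
decomposition exists. In particular, a group in case (g) may still preserve one,
and deciding this in polynomial time needs a further idea.

\end{document}
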